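# The zeroth law of turbulence for the one-dimensional compressible Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider an isentropic viscous gas between two walls, with any adiabatic exponent γ > 1, driven by a fixed white-in-time force and without damping. We prove that invariant measures exist and that all moments of their energy are bounded uniformly in the viscosity. For every nonzero force, the mean viscous dissipation stays bounded away from zero as the viscosity vanishes. The proof is a quantitative form of stochastic compensated compactness.

## 1. Introduction

Consider
$$
d\rho+(\rho u)_x\,dt=0,\qquad d(\rho u)+(\rho u^2+p)_x\,dt=\nu u_{xx}\,dt+\rho\,\sigma(x)\cdot dW \tag{1}
$$
on a bounded interval, with $u=0$ at the endpoints, $p=\kappa\rho^\gamma$, $\gamma>1$ and $0<\nu\le\nu_0$. Here $\sigma\cdot dW=\sum_k\sigma_k\,dW_k$, the $W_k$ are independent Brownian motions, $\sigma_k\in H^2\cap H^1_0$, and $\sum_k\|\sigma_k\|_{H^2}^2<\infty$. We write $|\sigma|^2=\sum_k\sigma_k^2$. The force does not depend on $\nu$.

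The *zeroth law of turbulence* asserts that, in statistical equilibrium, the mean energy stays bounded as $\nu\to0$ while the mean dissipation $\nu\,\mathbb E\|u_x\|_2^2$ stays positive (see [9]). For white-in-time forcing the main difficulty is the energy bound, since the energy balance only bounds the kinetic energy by $O(1/\nu)$.

### Previous results

- The law is known for Burgers' equation and convex scalar conservation laws: see E, Khanin, Mazel and Sinai [10] and Boritchev [2]. These proofs use variational formulas or maximum principles that (1) lacks.
- For the three-dimensional incompressible equations, Bruè and De Lellis [4] obtained anomalous dissipation on a finite time interval, with forces that depend on $\nu$.
- For (1), Coti Zelati, Glatt-Holtz and Trivisa [6] constructed an invariant measure at fixed viscosity when $\gamma=1$. They state the case $\gamma>1$ as an open problem. Donatelli, Pescatore and Spirito [8] treat $\gamma>1$ after adding capillarity and linear damping.
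- Stationary weak solutions were constructed at fixed viscosity in three dimensions by Breit, Feireisl, Hofmanová and Maslowski [3], and for the linearly damped one-dimensional Euler equations by Kuan, Tawri and Trivisa [15].

To my knowledge, no viscosity-independent bound on the stationary energy was known for (1).

### Results

After rescaling, the interval is $(0,\frac12)$, the mean density is $1$, and $\kappa=\theta^2/\gamma$ with $\theta=(\gamma-1)/2$. Extend $\rho$ evenly, and $u$ and $\sigma_k$ oddly, to $\mathbb T=\mathbb R/\mathbb Z$. Spatial integrals are over $\mathbb T$. The phase space is
$$
\mathcal X=\Big\{(\rho,u)\in H^1(\mathbb T)^2:\ \rho>0\text{ even},\ u\text{ odd},\ \int\rho=1\Big\}.
$$
In particular $\int\rho u=0$. Put $c=\rho^\theta$, $y=\nu\rho_x/\rho^2$, $v=u+y$, and
$$
E=\int\Big(\frac{\rho u^2}2+\frac p{\gamma-1}\Big),\quad B=\int\Big(\frac{\rho v^2}2+\frac p{\gamma-1}\Big),\quad H=E+B,\quad D=\nu\int(u_x^2+c_x^2).
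$$
Thus $E$ is the energy and $B$ is the Bresch–Desjardins entropy. By Lemma 4 below, (1) defines a Markov process on $\mathcal X$.

**Theorem 1.** For each integer $n\ge0$ there is $C_n$, depending only on $n,\gamma,\nu_0$ and $\sup|\sigma|$, such that for every initial state in $\mathcal X$ and every $t\geq 0$,
$$
\mathbb E\int_0^tH^n(1+D)\,ds\le C_n\big(H(0)^{n+1}+t\big).
$$

**Theorem 2 (zeroth law).** Let $\gamma>1$ and $0<\nu\le\nu_0$.

(a) System (1) has an invariant probability measure on $\mathcal X$.

(b) Every invariant probability measure $\mu$ satisfies
$$
\mathbb E_\mu\big[H^n(1+D)\big]\le C_n\quad(n\ge0),\qquad \mathbb E_\mu\int\big(\rho|u|^3+\rho^{\gamma+\theta}+\rho^{\gamma+1}\big)\le C.
$$

(c) If $\sigma\not\equiv0$, every invariant probability measure satisfies
$$
0<c_0\le\nu\,\mathbb E_\mu\|u_x\|_2^2\le\tfrac12\sup|\sigma|^2.
$$

The constants do not depend on $\nu$ or $\mu$.

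The force may have any amplitude, and it may consist of one mode supported in a small interval. Part (a) settles the existence problem of [6].

**Corollary 3.** Let $(\rho_i,u_i)$ be stationary solutions with $\nu_i\to0$. A subsequence of $(\rho_i,\rho_iu_i)$ converges in law, in $L^1_{loc}([0,\infty)\times\mathbb T)\cap C([0,\infty);H^{-3})$, to a stationary martingale weak solution $(\rho,m)$ of (1) with $\nu=0$. Its energy has all moments, and in distributions in time
$$
dE=\tfrac12\int\rho|\sigma|^2dx\,dt+\int m\sigma\,dx\cdot dW-\mathcal D .
$$
Here $\mathcal D\ge0$ is a random measure whose mean per unit time is $\lim\nu_i\mathbb E\|\partial_xu_i\|_2^2$. This is positive if $\sigma\not\equiv0$.

We do not claim uniqueness of $\mu$, or further entropy inequalities for the limit.

### Method

Berthelin and Vovelle [1] constructed solutions of the stochastic isentropic Euler equations on finite time intervals. Their idea is to apply Itô's formula to the whole family of kinetic entropies of Lions, Perthame and Tadmor [16], and then use the div–curl lemma to exclude oscillations.

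We use this idea to exclude large energy. A gas of energy $U^2\gg1$ crosses the interval in time $1/U$. If it dissipated little over a much longer time, it would be a rapidly oscillating flow with small entropy production, which div–curl relations should forbid.

Since $U\to\infty$, there is no limiting Young measure to reduce. We use instead an exact two-point identity, in the spirit of the interaction identities of Golse and Perthame [12] and Goldman, Josien and Otto [11]. As in Chen and Perepelitsa [5], $D$ controls the entropy production caused by physical viscosity.

Unless stated otherwise, constants in $\lesssim$ and $O(\cdot)$ depend only on $\gamma,\nu_0$ and $\sup|\sigma|$.

## 2. Strong solutions

A strong solution is an adapted solution with paths in $C_t\mathcal X$ and $u\in L^2_{t,loc}H^2$. In the Lagrangian mass coordinate, the spatial derivative is $\rho^{-1}\partial_x$ and $d\log\rho=-u_x\,dt$. Differentiating this identity gives $dy=-\nu\rho^{-1}u_{xx}\,dt$. Hence, along almost every particle path,
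$$
du=\rho^{-1}(\nu u_{xx}-p_x)\,dt+\sigma\cdot dW,\qquad dv=-\rho^{-1}p_x\,dt+\sigma\cdot dW. \tag{2}
$$
Since $yp_x=\nu c_x^2$, Itô's formula gives
$$
\begin{aligned}
dE&=\Big(-\nu\int u_x^2+\tfrac12\int\rho|\sigma|^2\Big)dt+\int\rho u\sigma\,dx\cdot dW,\\
dB&=\Big(-\nu\int c_x^2+\tfrac12\int\rho|\sigma|^2\Big)dt+\int\rho v\sigma\,dx\cdot dW.
\end{aligned}\tag{3}
$$
The quadratic variation rates are $O(E)$ and $O(B)$ respectively. As $\rho=1$ somewhere,
$$
\nu\|\log\rho\|_\infty\le\int\rho|y|\lesssim H^{1/2}. \tag{4}
$$
Thus, for fixed $\nu$, a bound on $H$ bounds $\|\rho\|_{H^1}$, $\|1/\rho\|_\infty$ and $\|u\|_2$. The sets
$$
\mathcal K_R=\{(\rho,u)\in\mathcal X:\ H\le R,\ \|u_x\|_2\le R\}
$$
are compact in $L^2\times L^2$.

**Lemma 4.** Every initial state in $\mathcal X$ has a unique global strong solution, and these solutions form a strong Markov process. Its semigroup $\mathcal P_t$ maps bounded $L^2$-continuous functions to functions that are $L^2$-continuous on each $\mathcal K_R$.

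*Proof.* This is the usual pathwise construction (compare [6]). Constants in this proof may depend on $\nu$ and on bounds for the solutions.

Fix a path of $w=\sum\sigma_kW_k\in C_tH^2$. Given $\bar u$ in the ball of radius $R$ of $L^\infty(0,T;H^1)\cap L^2(0,T;H^2)$, solve $\rho_t+(\rho\bar u)_x=0$ by characteristics. Then solve the linear parabolic equation
$$
(u-w)_t=\nu\rho^{-1}u_{xx}-\bar u\bar u_x-\rho^{-1}p_x .
$$
Since $\int_0^T\|\bar u\|_{H^2}\le R\sqrt T$, for small $T$ the bounds on $\|\rho\|_{H^1}$ and $\|1/\rho\|_\infty$ are independent of $R$. Testing with $-(u-w)_{xx}$ shows that $\bar u\mapsto u$ preserves the ball if $R$ is large and $T$ is small.

Differences satisfy
$$
\begin{aligned}
\tfrac d{dt}\|\delta\rho\|_2^2&\le C\|\bar u\|_{H^2}\|\delta\rho\|_2^2+C\|\delta\bar u\|_{H^1}\|\delta\rho\|_2,\\
\tfrac d{dt}\|\delta u\|_2^2+C^{-1}\|\delta u_x\|_2^2&\le C\big(\|\delta u\|_2^2+\|\delta\bar u\|_2^2+(1+\|u\|_{H^2}^2)\|\delta\rho\|_2^2\big).
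\end{aligned}
$$
So for small $T$ the map is a contraction in $L^\infty L^2\cap L^2H^1$. With Gronwall's lemma, the same inequalities give uniqueness, and $L^2$-Lipschitz dependence on the data among solutions with common bounds. The solution is a measurable, nonanticipating function of the data and the increments of $w$. This gives the strong Markov property.

By (3), $\sup_{s\le t}H$ and $\int_0^tD$, taken up to the maximal existence time, are bounded in probability, uniformly for data in $\mathcal K_R$. Test again with $-(u-w)_{xx}$ and use $\|u\|_\infty^2\le\|u_x\|_2^2\in L^1_t$. Gronwall's lemma bounds $u$ in $L^\infty H^1\cap L^2H^2$ with the same uniformity. Hence solutions are global, and they depend continuously in probability on data in $\mathcal K_R$. ∎

Set $r=1+|u|+c$ and $M_s=\int\rho r^s$. Since $\int p\ge\kappa$, we have $M_2\asymp E\gtrsim1$.

**Lemma 5.** On $\mathcal X$,
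$$
\nu\|r\|_\infty^2+\nu\|p\|_\infty\lesssim1+D,\qquad
\nu\|\rho\|_\infty\lesssim E^{-(1-1/\gamma)}(1+D),\qquad
\nu\|\rho r^2\|_\infty\lesssim E(1+D).
$$

*Proof.* The first bound holds because $u(0)=0$, $\rho=1$ somewhere, and $|(\rho^{\gamma/2})_x|\lesssim\sqrt\rho\,|c_x|$. It implies $\nu E\lesssim1+D$. The second bound then follows from $\nu\|\rho\|_\infty=\nu^{1-1/\gamma}(\nu\|\rho\|_\infty^\gamma)^{1/\gamma}$.

For the third, note that $|\rho_x|\lesssim\rho|c_x|$ where $\rho\geq1$. Therefore
$$
\|(\rho-1)_+r^2\|_\infty\lesssim\int\rho r^2(|u_x|+|c_x|)\lesssim\|\rho r^2\|_\infty^{1/2}(ED/\nu)^{1/2}.
$$
Add $\|r\|_\infty^2$ and use Young's inequality. ∎

## 3. A stochastic interaction identity

Let $z,z_*$ be independent auxiliary variables on $(-1,1)$, with density proportional to $(1-z^2)^\lambda$, where $\lambda=\frac{3-\gamma}{2(\gamma-1)}>-\frac12$. Write $\langle\cdot\rangle$ for the average over these variables, and set
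$$
\xi=u+cz,\qquad b=u+\theta cz=\xi+(\theta-1)cz.
$$
The density of $z$ lies in $L^q$ for some $q>2$. By Hölder's inequality,
$$
c\,\langle|g(\xi)|\rangle\lesssim c^{1/2}\|g\|_{L^2(\mathbb R)},\qquad \sup_{\zeta\in\mathbb R}c\,\langle|\xi-\zeta|^{-1/2}\rangle\lesssim c^{1/2}. \tag{5}
$$

For $g\in C^2(\mathbb R)$, the functions $\eta_g=\rho\langle g(\xi)\rangle$ and $q_g=\rho\langle b\,g(\xi)\rangle$ are an entropy–flux pair for the Euler equations [16]. Itô's formula gives
$$
d\eta_g+\partial_x\big(q_g-\nu u_x\langle g'(\xi)\rangle\big)dt=\langle\Gamma g''(\xi)\rangle\,dt+\rho\langle g'(\xi)\rangle\,\sigma\cdot dW, \tag{6}
$$
where
$$
\Gamma=\tfrac12\rho|\sigma|^2-\nu u_x(u_x+zc_x),\qquad\int\sup_z|\Gamma|\,dx\lesssim1+D.
$$
Define the *velocity distribution* $F=F_t$, a probability measure on $\mathbb R$, by $\int g\,dF=\int\eta_g\,dx$.

A subscript $*$ denotes evaluation at $(x_*,z_*)$. Let $\varphi$ be the odd periodic function equal to $\frac12-x$ on $(0,1)$, so that $\varphi'=\delta_0-1$. For antisymmetric $\psi\in C^2(\mathbb R^2)$, evaluated at $(\xi,\xi_*)$, define
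$$
\begin{aligned}
Q_\psi&=\iint\varphi(x-x_*)\rho\rho_*\langle\psi\rangle\,dx\,dx_*,\\
L_\psi&=\theta\int\rho^2\langle(\xi-\xi_*)\psi\rangle\big|_{x_*=x}\,dx,\\
N_\psi&=\iint\rho\rho_*\langle(b-b_*)\psi\rangle\,dx\,dx_* .
\end{aligned}
$$

**Lemma 6.** We have
$$
dQ_\psi=(L_\psi-N_\psi+R_\psi)\,dt+d\mathcal M_\psi. \tag{7}
$$
The local martingale $\mathcal M_\psi$ has quadratic variation rate $\lesssim(\iint|\partial_1\psi|\,dF\,dF)^2$, and
$$
|R_\psi|\lesssim(1+D)\sup_{\zeta}\int|\partial_1^2\psi(\zeta,\cdot)|\,dF+\iint|\partial_1\partial_2\psi|\,dF\,dF+V_\psi,
$$
where
$$
V_\psi=\nu\int|u_x|\Big(\rho\langle|\partial_1\psi|\rangle\big|_{x_*=x}+\int\rho_*\langle|\partial_1\psi|\rangle\,dx_*\Big)dx .
$$
If $\partial_1\psi$ is bounded, then
$$
V_\psi\lesssim\|\partial_1\psi\|_\infty E^{-(1-1/\gamma)/2}(1+D). \tag{8}
$$

*Proof.* For a sum of products $g(\xi)\tilde g(\xi_*)$, apply (6) and Itô's product rule, and integrate the fluxes by parts. The inviscid fluxes contribute
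$$
\iint\varphi'(x-x_*)\rho\rho_*\langle(b-b_*)\psi\rangle=L_\psi-N_\psi,
$$
because $b-b_*=\theta(\xi-\xi_*)$ when $x=x_*$. By antisymmetry, the remaining drift is
$$
R_\psi=2\iint\varphi\,\rho_*\langle\Gamma\partial_1^2\psi\rangle-2\nu\iint\varphi'\,u_x\rho_*\langle\partial_1\psi\rangle+\iint\varphi\,\rho\rho_*(\sigma\cdot\sigma_*)\langle\partial_1\partial_2\psi\rangle,
$$
and $d\mathcal M_\psi=2\iint\varphi\,\rho\rho_*\langle\partial_1\psi\rangle\sigma\cdot dW$.

The formula extends to general $\psi$ by polynomial approximation in $C^2_{loc}$, since $u$ and $c$ are almost surely bounded on bounded time intervals. The stated bounds follow from these expressions. For (8), use $\nu\int|u_x|(\rho+1)\lesssim(D\,\nu\|\rho\|_\infty)^{1/2}$ and Lemma 5. ∎

For every $\psi$ used below, the quadratic variation rate is $O(E^2)$. Since $\int\rho u=0$, the choice $\psi=g(\xi)-g(\xi_*)$ gives
$$
L_\psi=2\theta\int\rho^2c\,\langle zg(\xi)\rangle,\qquad N_\psi=2\int q_g. \tag{9}
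$$

Write $j(\zeta)=(1+\zeta^2)^{1/2}$. The next lemma is a reverse Hölder inequality. It will show that, unless dissipation is large, the energy cannot be carried by a small fraction of the mass.

**Lemma 7.** There are a constant $c_1>0$ and a functional $\mathcal Q=Q_\psi$, with $|\mathcal Q|\lesssim E$, whose drift is at least
$$
c_1M_3-CM_{1/2}^6-CE^{3/4}(1+D).
$$

*Proof.* Let $g(\zeta)=\zeta j(\zeta)$, a smooth version of the weight $\zeta|\zeta|$ used in [16]. It is odd, $j\le g'\le2j$, and $g''$ is bounded.

The function $u\mapsto\langle g(u+cz)\rangle$ is odd and has derivative at least $|u|$. Hence $u\langle g(\xi)\rangle\ge|u|^3/2$. Also
$$
\langle zg(\xi)\rangle=c\Big\langle z^2\int_0^1g'(u+scz)\,ds\Big\rangle\asymp cr,
$$
where the lower bound comes from those $z$ with the sign of $u$. By (9), the kernel $\psi_1=g(\xi)-g(\xi_*)$ satisfies
$$
L_{\psi_1}\lesssim\int\rho^2c^2r,\qquad M_3\lesssim1+N_{\psi_1}.
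$$

Next let $\psi_2=(\xi-\xi_*)j(\xi)^{1/2}j(\xi_*)^{1/2}$. Restricting to $z,z_*$ of modulus at least $\frac12$ and with the sign of $u$, we get $L_{\psi_2}\gtrsim\int\rho^2c^2r$. Moreover
$$
|N_{\psi_2}|\lesssim M_{5/2}M_{1/2}\le M_3^{5/6}M_{1/2}.
$$
Take $\psi=A\psi_2-\psi_1$, with the constant $A$ so large that $L_\psi\ge0$. By Young's inequality and $M_{1/2}\ge1$,
$$
L_\psi-N_\psi\ge c_1M_3-CM_{1/2}^6 .
$$

Finally, $|Q_\psi|\lesssim M_2$, and
$$
|\partial_1\psi|\lesssim j(\xi)+j(\xi_*)^{3/2},\quad|\partial_1^2\psi|\lesssim j(\xi_*)^{3/2},\quad|\partial_1\partial_2\psi|\lesssim j(\xi)^{1/2}+j(\xi_*)^{1/2}.
$$
Lemma 5 gives
$$
V_\psi\lesssim D^{1/2}\Big((\nu\|\rho r^2\|_\infty M_1)^{1/2}+\nu^{1/2}\|r\|_\infty+M_{3/2}\Big)\lesssim E^{3/4}(1+D).
$$
The other terms of $R_\psi$ obey the same bound. ∎

## 4. Large energy forces large dissipation

Let $\Delta(t)=\int_0^tD\,ds$, and fix
$$
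\varepsilon=\min\Big\{\frac1{4(\theta+2)},\ \frac12\Big(1-\frac1\gamma\Big)\Big\}<\frac18 .
$$

**Proposition 8.** There is $U_0$, independent of $\nu$, with the following property. Suppose the initial state is deterministic and $E(0)=U^2$ with $U\ge U_0$. Put $T=U^{-1/2}$. If $\tau\le T$ is a stopping time such that, almost surely,
$$
U^2/2\le E\le2U^2\ \text{ on }[0,\tau],\qquad\Delta(\tau)\le TU^\varepsilon,
$$
then $\mathbb E\tau<T/2$.

*Proof.* Otherwise there is a sequence of viscosities, initial states and stopping times satisfying the hypotheses, with $U\to\infty$ and $\mathbb E\tau\ge T/2$. Write
$$
[\Phi]=\frac1T\,\mathbb E\int_0^\tau\Phi\,dt.
$$
Then $\frac12\le[1]\le1$ and $[1+D]\lesssim U^\varepsilon$. Optional stopping in (7) gives
$$
\big|[L_\psi]-[N_\psi]\big|\le[|R_\psi|]+2U^{1/2}\,\mathbb E\sup_{t\le\tau}|Q_\psi|. \tag{10}
$$

**Step 1: density bounds.** Let $X=\int\rho^2c^{1/2}$ and $J=\int\rho c^{1/2}$. Take $\psi=(\xi-\xi_*)j(\xi-\xi_*)^{-3/2}$. This kernel and its derivatives are bounded, so $|Q_\psi|\lesssim1$ and $|R_\psi|\lesssim1+D$.

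The integrand of $L_\psi$ is nonnegative. Restricting it to $c\ge1$ and $|z-z_*|\ge\frac12$ gives $X\lesssim1+L_\psi$. To bound $N_\psi$, use
$$
b-b_*=(\xi-\xi_*)+(\theta-1)(cz-c_*z_*), \tag{11}
$$
the inequality $|\psi|\le|\xi-\xi_*|^{-1/2}$, and (5). They give $|N_\psi|\lesssim M_{1/2}\lesssim U^{1/2}$. By (10), $[X]\lesssim U^{1/2}$.

Put $\alpha=\theta/(\theta+2)<1$. Jensen's inequality for the measure $\rho\,dx$ gives $J\le X^\alpha$. Also $J\le M_{1/2}\lesssim U^{1/2}$. Thus
$$
[X]\lesssim U^{1/2},\qquad[J^2]\lesssim U^{(1+\alpha)/2}. \tag{12}
$$

**Step 2: the velocity distribution changes slowly.** Define
$$
a(\zeta)=\frac{1+\zeta^2}{U^2+\zeta^2},\qquad K=j^{-1-1/\theta},\qquad f_t=K*(aF_t),\qquad Y_t^2=\int af_t\,dF_t\le1 .
$$
The number $Y_t$ measures how concentrated $F_t$ is at unit scale, among velocities of order $U$ or larger.

Uniformly in $U\geq1$, we have $|a'|+|a''|\lesssim a\le1$, $|K'|+|K''|\lesssim K$ and $K*K\lesssim K$. The last inequality gives $\|f_t\|_2\lesssim Y_t$. Since $|f_t'|+|f_t''|\lesssim f_t$, it follows that
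$$
\|f_t\|_2+\|f_t\|_\infty\lesssim Y_t,\qquad|(af_t)'|+|(af_t)''|\lesssim af_t\lesssim Y_t. \tag{13}
$$

Let $G_t=\int af_0\,dF_t$, so that $G_0=Y_0^2$. By (6), integrated in $x$, and (13), $G$ has drift $O((1+D)Y_0)$ and quadratic variation rate $O(G^2)$.

Likewise, Itô's product rule applies to
$$
Y^2=\iint a(\zeta)a(\zeta_*)K(\zeta-\zeta_*)\,F(d\zeta)F(d\zeta_*).
$$
Its drift is $2\int\langle\Gamma(af_t)''(\xi)\rangle\,dx+O(Y^2)=O((1+D)Y)$, and its quadratic variation rate is $O(Y^4)$.

Put $\bar Y=\sup_{t\le\tau}Y_t$. By the Burkholder–Davis–Gundy inequality, the expected suprema of the two martingale parts are at most $C\sqrt T\,\mathbb E\sup_{t\le\tau}G$ and $C\sqrt T\,\mathbb E\bar Y^2$. As $T\to0$, absorption gives
$$
\mathbb E\sup_{t\le\tau}|G_t-Y_0^2|\lesssim TU^\varepsilon Y_0+\sqrt T\,Y_0^2,\qquad\mathbb E\bar Y^2\lesssim Y_0^2+T^2U^{2\varepsilon}. \tag{14}
$$

**Step 3: large velocities are spread out.** Take $\psi=g(\xi)-g(\xi_*)$ with
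$$
g(\zeta)=\frac{U\zeta}{U^2+\zeta^2}\,f_0(\zeta).
$$
Then $\|g\|_2+\|g\|_{C^2}\lesssim Y_0$ and $\zeta g\ge Uaf_0-f_0/U$. Also
$$
\int q_g\,dx=\int\zeta g\,dF+(\theta-1)\int\rho c\langle zg(\xi)\rangle\,dx.
$$
By (5), (9) and Lemma 6,
$$
N_\psi\ge2UG-CY_0(1+J),\quad|L_\psi|\lesssim Y_0X,\quad|Q_\psi|\lesssim Y_0,\quad|R_\psi|\lesssim Y_0(1+D).
$$
So (10) and (12) give $[G]\lesssim U^{-1/2}Y_0$.

On the other hand, (14) and $[1]\ge\frac12$ give $[G]\ge Y_0^2/4-CTU^\varepsilon Y_0$ for large $U$. Therefore $Y_0\lesssim U^{-1/2+\varepsilon}$, and
$$
\mathbb E\bar Y^2\lesssim U^{-1+2\varepsilon}. \tag{15}
$$

**Step 4: large velocities carry little mass.** Take
$$
\psi=a(\xi)a(\xi_*)(\xi-\xi_*)\,j(\xi-\xi_*)^{-2-1/\theta}.
$$
This kernel and its derivatives up to order two are $O(a(\xi)a(\xi_*)K(\xi-\xi_*))$. By Lemma 6 and (13),
$$
|Q_\psi|\lesssim Y^2,\qquad|R_\psi|\lesssim(1+D)\big(Y+U^{-(1-1/\gamma)}\big).
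$$
Distinguishing whether or not $j(\xi-\xi_*)\ge U^{1/2}$, we find
$$
0\le(\xi-\xi_*)\psi\le U^{-1/(2\theta)}+U^{1/2}a(\xi)a(\xi_*)K(\xi-\xi_*).
$$
By (5), the second term of (11) contributes at most $C\int\rho c\langle f_t(\xi)\rangle\lesssim YJ$ to $|N_\psi|$. Hence
$$
|N_\psi|\lesssim U^{-1/(2\theta)}+U^{1/2}Y^2+YJ.
$$
Now use (10), (12), (15), the Cauchy–Schwarz inequality and the almost sure bound on $\Delta(\tau)$:
$$
[L_\psi]\lesssim U^{-1/(2\theta)}+U^{-1/2+2\varepsilon}+U^{\varepsilon-(1-1/\gamma)}+U^{\varepsilon-(1-\alpha)/4}.
$$
Since $(1-\alpha)/4=1/(2(\theta+2))$, all exponents are negative. Thus $[L_\psi]\to0$.

Fix $\delta\in(0,1)$ and consider a point where $|u|\ge\delta U$ and $\rho\ge\delta$. If $z,z_*$ have the sign of $u$ and $|z-z_*|\ge\frac12$, then $a(\xi),a(\xi_*)\ge\delta^2/2$ and $c/2\le|\xi-\xi_*|\le c$. At such a point, therefore,
$$
\langle(\xi-\xi_*)\psi\rangle\big|_{x_*=x}\ge C_\delta^{-1}c^{-1/\theta}=C_\delta^{-1}\rho^{-1}.
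$$
The set $\{\rho<\delta\}$ has mass at most $\delta$. So $\int_{|u|\ge\delta U}\rho\le\delta+C_\delta L_\psi$. By Hölder's inequality,
$$
M_{1/2}\le1+J+(\delta U)^{1/2}+CU^{1/2}(\delta+C_\delta L_\psi)^{3/4}.
$$
By (12), $[J]=o(U^{1/2})$. Letting $U\to\infty$ and then $\delta\to0$, we obtain $[M_{1/2}]=o(U^{1/2})$.

**Step 5: contradiction.** Up to time $\tau$ we have $M_3\ge M_2^{3/2}\gtrsim U^3$ and $M_{1/2}^6\lesssim U^{5/2}M_{1/2}$. Lemma 7 therefore gives
$$
U^3\lesssim[M_3]\lesssim U^{5/2}[M_{1/2}]+U^{3/2+\varepsilon}+U^{5/2}=o(U^3),
$$
which is impossible. ∎

## 5. Proof of Theorem 1

The functional $H$ can also be large because of density gradients near vacuum, where $D$ is weak. A second functional handles this case. Put
$$
\Pi=\int(\rho u^2+p)\ge\kappa,\qquad Z=\varphi*(\rho u)+\nu\log\rho,\qquad\Lambda=\frac12\int\rho(v^2-u^2)Z .
$$
The use of $Z$ goes back to Kazhikhov and Shelukhin [14].

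**Lemma 9.** We have $|\Lambda|\lesssim H^{3/2}$. The quadratic variation rate of $\Lambda$ is $O(H^2)$, and its drift is
$$
\Pi\,(H-2E)+O\big((EH)^{1/2}(1+D)\big).
$$

*Proof.* We have $Z_x=\rho v$, and $\|Z\|_\infty\lesssim H^{1/2}$ by (4). Let $S=\varphi*(\rho\sigma)$, so that $|S|\lesssim1$. The momentum equation gives
$$
d\big(\varphi*(\rho u)\big)=(\Pi-\rho u^2-p+\nu u_x)\,dt+S\cdot dW.
$$
Write $\beta=(v^2-u^2)/2=uy+y^2/2$. Along particle paths, using (2),
$$
dZ=(\Pi-p)\,dt+S\cdot dW,\qquad d\beta=-\nu\rho^{-1}(c_x^2+uu_{xx})\,dt+y\,\sigma\cdot dW.
$$
The bounds on $\Lambda$ and its quadratic variation follow. Since $\int\rho\beta=B-E=H-2E$, one integration by parts shows that the drift equals
$$
\Pi(H-2E)-\int\rho\beta p+\nu\int Z(u_x^2-c_x^2)+\nu\int\rho vuu_x+\int\rho y\,\sigma\cdot S .
$$
The third and fifth terms are $O(H^{1/2}(1+D))$. For the second, use $\rho py=\nu p_x/\gamma$ and Lemma 5:
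$$
\Big|\int\rho\beta p\Big|=\frac\nu\gamma\Big|-\int pu_x+\frac\nu2\int c_x^2\Big|\lesssim(D\,\nu\|p\|_\infty E)^{1/2}+D\lesssim E^{1/2}(1+D).
$$
The fourth term is at most $C(D\,\nu\|\rho u^2\|_\infty H)^{1/2}\lesssim(EH)^{1/2}(1+D)$ in absolute value, again by Lemma 5. ∎

For a deterministic initial state, put $h=H(0)$ and $e=\max\{E(0),h^{3/4}\}$. Set
$$
T=\begin{cases}E(0)^{-1/4}&\text{if }E(0)>h^{3/4},\\ h^{2/3}&\text{otherwise.}\end{cases}
$$
Let $\tau$ be the first time at which one of the following holds:
$$
t=T,\qquad\Delta(t)=Th^{\varepsilon/3},\qquad|E(t)-E(0)|=e/2,\qquad|H(t)-h|=h/2. \tag{16}
$$

**Proposition 10.** If $h$ exceeds a constant independent of $\nu$, then $\mathbb E\Delta(\tau)\ge\frac14h^{\varepsilon/3}\,\mathbb E\tau$.

*Proof.* We first show that $\mathbb E\tau\le T/2$. If $E(0)=U^2>h^{3/4}$, then $h^{\varepsilon/3}\le U^\varepsilon$ and Proposition 8 applies. Otherwise $E\le2h^{3/4}$ and $H-2E\ge h/4$ on $[0,\tau]$. Lemma 9 then gives
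$$
h\,\mathbb E\tau\lesssim h^{3/2}+h^{7/8+\varepsilon/3}T=o(hT).
$$
So in both cases $\mathbb P(\tau<T)\ge\frac12$.

By (3), the accumulated drifts of $E$ and $H$ up to time $\tau$ are $O(h^{2/3+\varepsilon/3})=o(h^{3/4})$. Their martingale parts at time $\tau$ have variances $O(eT)$ and $O(hT)$. By Chebyshev's inequality, the last two conditions in (16) hold at time $\tau$ with probability $O(h^{-1/12})$. Hence $\Delta(\tau)=Th^{\varepsilon/3}$ with probability at least $\frac14$. ∎

*Proof of Theorem 1.* By (3) and Itô's formula, for a constant $A_n$,
$$
dH^{n+1}\le\big(A_nH^n-H^nD\big)\,dt+d(\text{local martingale}). \tag{17}
$$
On $[0,\tau]$ we have $h/2\le H\le2h$. By Proposition 10 there is $h_n$, independent of $\nu$, such that for $h\ge h_n$,
$$
\mathbb EH(\tau)^{n+1}+\mathbb E\int_0^\tau H^n\,dt\le h^{n+1}. \tag{18}
$$
For $h<h_n$, redefine $\tau$ as the minimum of $1$ and the first time that $H=2h_n$. Then (18) holds with $(A_n+1)(2h_n)^n\,\mathbb E\tau$ added on the right.

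Restart this rule at each stopping time, obtaining $0=t_0<t_1<\cdots$. Almost surely $t_i\to\infty$. Indeed, on a bounded time interval each cycle either lasts a time bounded below, or changes one of the continuous processes $E,H,\Delta$ by an amount bounded below.

By the strong Markov property, the inequality for each cycle holds conditionally at its starting time $t_i$. Multiply it by $\mathbf 1_{\{t_i<t\}}$, take expectations, and sum over $i<\ell$. The terms in $H^{n+1}$ are bounded for each $\ell$, and they telescope. The cycles that start before time $t$ with $H<h_n$ have total length at most $t+1$. Letting $\ell\to\infty$ gives
$$
\mathbb E\int_0^tH^n\,ds\le H(0)^{n+1}+C_n(t+1).
$$
By (17) and localization, $\mathbb E\int_0^tH^nD\,ds$ satisfies a bound of the same form. Since $H\gtrsim1$, the theorem follows. ∎

## 6. Proof of Theorem 2

**(a)** Let $\mu_t$ be the average over $[0,t]$ of the laws of the solution starting from $(1,0)$. By Theorem 1, $\mu_t(\mathcal K_R^c)\le C_\nu/R$ for $t\ge1$. So along some sequence $t\to\infty$, the measures $\mu_t$ converge weakly on $L^2\times L^2$ to a probability measure $\mu$ with the same tail bound. In particular $\mu(\mathcal X)=1$.

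Let $\Phi$ be bounded and $L^2$-continuous. By Lemma 4 and Tietze's theorem, $\mathcal P_s\Phi$ agrees on $\mathcal K_R$ with a continuous function bounded by $\|\Phi\|_\infty$. We may therefore pass to the limit in
$$
\Big|\int(\mathcal P_s\Phi-\Phi)\,d\mu_t\Big|\le\frac{2s}{t}\|\Phi\|_\infty .
$$
Hence $\mu$ is invariant.

**(b)** Let $\mu$ be any invariant probability measure and let $A>0$. By invariance and Theorem 1,
$$
\int\min\{A,H^n(1+D)\}\,d\mu\le\int\min\{A,\,C_n(1+H^{n+1}/t)\}\,d\mu .
$$
Letting $t\to\infty$ and then $A\to\infty$ proves the first bound.

For the stationary solution, $\mathcal Q$ is now integrable and its martingale part is square integrable. Its accumulated drift therefore has mean zero. Since $M_{1/2}^6\lesssim E^{3/2}$, Lemma 7 gives $\mathbb E_\mu M_3\le C$. This bounds $\rho|u|^3$ and $\rho c^3=\rho^{\gamma+\theta}$.

For $\psi=\xi-\xi_*$, we have $L_\psi\asymp\int\rho^2c^2=\int\rho^{\gamma+1}$, $|N_\psi|\lesssim E$ and $|R_\psi|\lesssim1+D$. The same argument bounds $\mathbb E_\mu\int\rho^{\gamma+1}$.

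**(c)** By (3) and stationarity,
$$
\bar D:=\nu\,\mathbb E_\mu\|u_x\|_2^2=\tfrac12\,\mathbb E_\mu\int\rho|\sigma|^2 .
$$
This gives the upper bound.

Since $|\sigma|^2$ is continuous and not identically zero, there is a smooth $\omega$ with $\int\omega=1$ and $0\le\omega\le C_\sigma|\sigma|^2$. Test the momentum equation with a periodic primitive of $\omega-1$ and take expectations. By Hölder's inequality and (b),
$$
\kappa\le\mathbb E_\mu\Pi=\mathbb E_\mu\int\omega(\rho u^2+p-\nu u_x)
\le C_\sigma(\mathbb E_\mu M_3)^{2/3}\Big(\mathbb E_\mu\int\omega\rho\Big)^{1/3}+C_\sigma\bar D^{1/2}
\le C_\sigma\big(\bar D^{1/3}+\bar D^{1/2}\big).
$$
Thus $\bar D\ge c_0(\gamma,\nu_0,\sigma)>0$. ∎

## 7. Proof of Corollary 3

We use three published results.

1. *Chen–Perepelitsa* [5], in the form stated in [13, Theorem 1.2]. Suppose $\rho_i^{\gamma+1}+\rho_i^{\gamma+\theta}+\rho_i|u_i|^3$ is bounded in $L^1_{loc}$, and $\partial_t\eta_g+\partial_xq_g$ is precompact in $H^{-1}_{loc}$ for each $g\in C_c^2$. Then a subsequence of $(\rho_i,\rho_iu_i)$ converges almost everywhere.
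2. *Murat's lemma* [17]. A sequence bounded in $W^{-1,q}_{loc}$ for some $q>2$ is precompact in $H^{-1}_{loc}$ if it is the sum of a precompact sequence in $H^{-1}_{loc}$ and a bounded sequence in $L^1_{loc}$.
3. *Convergence of Itô integrals* [7, Lemma 2.1]. If Wiener processes converge uniformly in probability, and their predictable integrands converge in probability in $L^2(0,t;\ell^2)$, then the integrals converge in probability in $L^2(0,t)$.

**Tightness.** For $g\in C_c^2$, (5) gives
$$
|\eta_g|+|q_g|\le C(\operatorname{supp}g)\,\|g\|_\infty\,\rho(1+c^{1/2}). \tag{19}
$$
By Theorem 2(b), these functions are bounded in probability in $L^q_{loc}$, with $q=(2+2\theta)/(1+\theta/2)>2$.

In (6), the viscous flux tends to zero in probability in $L^2_{loc}$, and $\langle\Gamma g''\rangle$ is bounded in probability in $L^1_{loc}$. Since $\mathbb E\int\rho_i^2\le C$, the Itô integral is bounded in $L^2(\Omega;H^{1/4}_{t,loc}L^2_x)$. Its time derivative is therefore tight in $H^{-1}_{loc}$. By Murat's lemma, so is $\partial_t\eta_g+\partial_xq_g$.

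Choose a countable family of functions $g$ that is uniformly dense among those supported in each interval $[-n,n]$. Outside an event of arbitrarily small probability, uniformly in $i$, the local integral bounds hold with fixed constants, and each of these entropy productions lies in a fixed compact set. By (19), precompactness extends to every $g\in C^2_c$. The first cited result and uniform integrability now give tightness of $(\rho_i,\rho_iu_i)$ in $L^1_{loc}$.

The equations and Theorem 2(b) also bound a Hölder norm in time with values in $H^{-2}$, in probability. This gives tightness in $C([0,\infty);H^{-3})$.

**Passage to the limit.** By Skorokhod's theorem, we may assume that a subsequence converges almost surely, together with its Wiener processes. Shift invariance of the laws passes to the limit $(\rho,m)$, as does the independence of Wiener increments from the past.

The identity $\rho_ir_i^2=(\rho_ir_i^3)^{2/3}\rho_i^{1/3}$ shows that $\rho_ir_i^2$ is bounded in $L^{6/5}(\Omega\times(0,t)\times\mathbb T)$ and tends to zero in measure on $\{\rho=0\}$. Hence $m=0$ on that set. With $m^2/\rho$ defined as zero there, $\rho_iu_i^2\to m^2/\rho$ and $p(\rho_i)\to p(\rho)$ in $L^1$.

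By the third cited result, we can pass to the limit in the weak form of (1) and in the first identity of (3). The defect $\mathcal D$ is the distributional limit of $\nu_i\|\partial_xu_i\|_2^2$, so it is nonnegative. The energy moments are finite by Fatou's lemma. By stationarity, the mean of $\mathcal D$ per unit time is
$$
\tfrac12\,\mathbb E\int\rho|\sigma|^2=\lim_i\nu_i\,\mathbb E\|\partial_xu_i\|_2^2 ,
$$
which is at least $c_0$ when $\sigma\not\equiv0$. ∎

## References

[1] F. Berthelin, J. Vovelle, *Stochastic isentropic Euler equations*, Ann. Sci. Éc. Norm. Supér. 52 (2019); arXiv:1310.8093.

[2] A. Boritchev, *Sharp estimates for turbulence in white-forced generalised Burgers equation*, Geom. Funct. Anal. 23 (2013).

[3] D. Breit, E. Feireisl, M. Hofmanová, B. Maslowski, *Stationary solutions to the compressible Navier–Stokes system driven by stochastic forces*, Probab. Theory Related Fields 174 (2019).

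[4] E. Bruè, C. De Lellis, *Anomalous dissipation for the forced 3D Navier–Stokes equations*, Comm. Math. Phys. 400 (2023).

[5] G.-Q. Chen, M. Perepelitsa, *Vanishing viscosity limit of the Navier–Stokes equations to the Euler equations for compressible fluid flow*, Comm. Pure Appl. Math. 63 (2010).

[6] M. Coti Zelati, N. Glatt-Holtz, K. Trivisa, *Invariant measures for the stochastic one-dimensional compressible Navier–Stokes equations*, Appl. Math. Optim. 83 (2021); arXiv:1802.04000.

[7] A. Debussche, N. Glatt-Holtz, R. Temam, *Local martingale and pathwise solutions for an abstract fluids model*, Physica D 240 (2011).

[8] D. Donatelli, L. Pescatore, S. Spirito, *Invariant measures for the one-dimensional stochastic Navier–Stokes–Korteweg equations*, arXiv:2606.07423.

[9] T. D. Drivas, *Mathematical theorems on turbulence*, arXiv:2601.09619.

[10] W. E, K. Khanin, A. Mazel, Ya. Sinai, *Invariant measures for Burgers equation with stochastic forcing*, Ann. of Math. 151 (2000).

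[11] M. Goldman, M. Josien, F. Otto, *New bounds for the inhomogenous Burgers and the Kuramoto–Sivashinsky equations*, Comm. Partial Differential Equations 40 (2015).

[12] F. Golse, B. Perthame, *Optimal regularizing effect for scalar conservation laws*, Rev. Mat. Iberoam. 29 (2013).

[13] F. Huang, R. Pan, T. Wang, Y. Wang, X. Zhai, *Vanishing viscosity limit for isentropic Navier–Stokes equations with density-dependent viscosity*, arXiv:1009.3978.

[14] A. V. Kazhikhov, V. V. Shelukhin, *Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas*, J. Appl. Math. Mech. 41 (1977).

[15] J. Kuan, K. Tawri, K. Trivisa, *Statistically stationary solutions to the stochastic isentropic compressible Euler equations with linear damping*, arXiv:2510.27079.

[16] P.-L. Lions, B. Perthame, E. Tadmor, *Kinetic formulation of the isentropic gas dynamics and p-systems*, Comm. Math. Phys. 163 (1994).

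[17] F. Murat, *L'injection du cône positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$*, J. Math. Pures Appl. 60 (1981).
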